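\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
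\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[On Malle's conjecture for $S_3\times S_3\times S_3$]{On Malle's conjecture for composita of three cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong form of Malle's conjecture over $\Q$ for $S_3\times S_3\times S_3$ acting on $27$ points: the number of such fields with discriminant at most $X$ is asymptotic to $cX^{1/9}(\log X)^2$, where $c$ is an explicit Euler product. The conjecture also holds for the product of this group with any nilpotent group in its regular representation. Along the way we show that the number of cubic fields whose discriminant is at most $X$ and divisible by a squarefree integer $q$ is $O(X/q^{3/5-\epsilon})$, for all $q$ and $X$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and historical context}
Fix a transitive group $\Gamma\subset S_n$. A number field $F$ of degree $n$ is a \emph{$\Gamma$-field} if the Galois group of its Galois closure $\widetilde F$, acting on the embeddings of $F$, is isomorphic to $\Gamma$ as a permutation group. Write $\Disc(F):=|\disc(F)|$, and let $N(\Gamma;X)$ count the isomorphism classes of $\Gamma$-fields with $\Disc(F)\le X$. The \emph{index} $\ind(\gamma)$ of $\gamma\in S_n$ is $n$ minus the number of its orbits. Let $1/a(\Gamma)$ be the least index of a non-trivial element of $\Gamma$, and let $b(\Gamma)$ be the number of conjugacy classes of cyclic subgroups generated by elements of that index. Malle \cite{Mal02,Mal04} proposed the following asymptotic.

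\begin{conjecture}\label{conj}
There is a constant $c(\Gamma)>0$ for which
\[N(\Gamma;X)\sim c(\Gamma)X^{a(\Gamma)}(\log X)^{b(\Gamma)-1}.\]
\end{conjecture}

Kl\"uners \cite{Klu} found that the power of $\log X$ needs correcting for some groups. The cases in which Conjecture \ref{conj} is a theorem include the following.
\begin{itemize}
\item Abelian groups \cite{Wri}, the groups $S_3$, $S_4$ and $S_5$ \cite{DH,Bha05,Bha10}, and $D_4\subset S_4$ \cite{CDO}.
\item The regular representations of $S_3$ \cite{BF,BW}, $D_4$ \cite{SV} and $D_6$ \cite{KLST}, and $S_4$ acting on unordered pairs \cite{Yua}.
\item Large families of nilpotent groups and wreath products \cite{KP,ALWW}; see also \cite{AB}.
\item The products $S_n\times A$ with $n\in\{3,4,5\}$ and $A$ abelian, by Wang \cite{Wan} and Masri--Thorne--Tsai--Wang \cite{MTTW}. Mishra and Ray \cite{MR} replaced $A$ by a regular nilpotent group of order prime to $n!$.
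\end{itemize}

In the last item, one factor determines the order of growth and the other is nilpotent. Products of several symmetric groups present a further difficulty, which comes from class groups. Three cubic fields whose discriminants are bounded multiples of one squarefree number $q$ can generate a field of degree $27$ with discriminant about $q^{13}$, rather than $q^{27}$. The number of such triples is controlled by the third moment of
\[h(n):=\#\Cl(\Q(\sqrt{-n}))[3]\qquad(n\ge1\text{ squarefree}).\]
To discard them one wants $\sum_{n\le X}h(n)^3\ll X^{13/9-\delta}$. The bounds of Heath-Brown and Pierce \cite{HP} have exponent $23/18$ for the second moment and $14/9$ for the third, which is not enough. One must also treat all the intermediate configurations, in which the three discriminants share only part of their prime factors.

\subsection{Main results}
Let $G\subset S_d$ be a transitive nilpotent group, possibly trivial, such that
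\begin{equation}\label{hypG}
\ind(g)>d/3\quad\text{for every non-trivial }g\in G.
\end{equation}
Every nilpotent group in its regular representation satisfies \eqref{hypG}. From now on
\[\Gamma:=S_3\times S_3\times S_3\times G\subset S_{27d},\]
with the product action. Lemma \ref{index} shows that $a(\Gamma)=1/(9d)$ and $b(\Gamma)=3$.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds for $\Gamma$. That is,
\[N(\Gamma;X)\sim c(\Gamma)X^{\frac1{9d}}(\log X)^2\]
with $c(\Gamma)>0$. For $S_3\times S_3\times S_3\subset S_{27}$ the constant is
\[\frac1{26244}\prod_p\Big(1-\frac1p\Big)^3m_p,\qquad m_p:=\sum_{A_1,A_2,A_3}\frac{\Disc(A_1\otimes A_2\otimes A_3)^{-1/9}}{|\Aut A_1|\,|\Aut A_2|\,|\Aut A_3|},\]
where the $A_i$ run over the cubic \'etale $\Q_p$-algebras. For $p>3$,
\[m_p=1+3p^{-1}+3p^{-4/3}+p^{-13/9}+7p^{-2}+9p^{-7/3}+3p^{-22/9}.\]
\end{theorem}

The proof requires a uniformity estimate for cubic fields, which we record separately.

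\begin{theorem}\label{uniform}
For every squarefree $q$ and every $X\ge1$, the number of cubic fields $K$ with $q\mid\Disc(K)$ and $\Disc(K)\le X$ is $O_\epsilon(X/q^{3/5-\epsilon})$.
\end{theorem}

Bhargava, Taniguchi and Thorne \cite[Proposition 4.7]{BTT} obtain the optimal bound $O(X/q)$ for $q<X^{1/4-\epsilon}$. We need the whole range $q\le X$, and an exponent larger than $5/9$.

\subsection{Outline of the proof}
As in Wang \cite{Wan}, we first order composita by an invariant that agrees with the discriminant at small primes and ignores the interaction of the factors at large primes. As in Mishra--Ray \cite{MR}, only upper bounds are needed for the nilpotent factor. The main task is to show that composita whose factors share a large ramified prime are rare. We deduce this from two estimates for a maximal function $H^*(q)$, which measures how large $h$ can be on average over the multiples of $q$.

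The first is the pointwise bound $H^*(q)\ll q^{2/5+\epsilon}$. In three successive ranges we use the bound of Ellenberg--Venkatesh \cite{EV}, a count of solutions to $4P^3\equiv U^2 \pmod q$, and the functional equation of Shintani's zeta function. In the last range we amplify the count by passing from a field to its orders, an idea of Lemke Oliver--Wang--Wood \cite{LWW}.

The second is a mean square bound, which rests on $\sum_{n\le X}h(n)^2\ll X^{1+\epsilon}$. To a pair of $3$-torsion classes we attach an ideal in a pure cubic order, a lattice of rank four, and a rational plane of small covolume in that lattice. The lattices lie on a packet of torus orbits, whose volume is given by the class number formula. The passage from divisors of a cubic form to ideals goes back to Hooley \cite{Hoo}, and the unfolding over packets is in the spirit of \cite{ELMV}. The pairs for which the cubic algebra is not a field are removed by the sphere-packing method of Helfgott--Venkatesh \cite{HV}.

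\subsection{Organization}
Section \ref{s2} collects facts about discriminants of composita, cubic fields and $3$-torsion. Section \ref{s3} proves the pointwise bound for $H^*$ and Theorem \ref{uniform}. Section \ref{s4} proves the mean square bound. These are combined in Section \ref{s5} to prove Theorem \ref{main}.

\subsection{Outlook}
With four copies of $S_3$, the same strategy would need $\sum_{n\le X}h(n)^4\ll X^{40/27-\delta}$. Our estimates give only the exponent $5/3+\epsilon$, so three copies is the limit of the present method. We have not attempted to replace $\Q$ by a general number field.

\section{Preliminary results}\label{s2}
Throughout, $\epsilon$ is an arbitrarily small positive number whose value may change from line to line. Implied constants may depend on $\epsilon$ and $G$. Fields, algebras and rings are counted up to isomorphism. We write $\omega(n)$ for the number of primes dividing $n$, $\rad(n)$ for their product, and $\Disc_p$ for the $p$-part of $\Disc$.

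\subsection{Discriminants of composita}
A \emph{tuple} is a quadruple $\bK=(K_1,K_2,K_3,L)$ in which the $K_i$ are non-cyclic cubic fields and $L$ is a $G$-field. It is \emph{generic} if the Galois group of $\widetilde K_1\widetilde K_2\widetilde K_3\widetilde L$ is the full product $\Gamma$. For any tuple, put
\[Z_p(\bK):=\Disc_p(K_1\otimes K_2\otimes K_3\otimes L)^{\frac1{9d}},\qquad Z(\bK):=\prod_pZ_p(\bK).\]
Note that $Z_p(\bK)$ depends only on the algebras $K_i\otimes\Q_p$ and $L\otimes \Q_p$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item Every $\Gamma$-field is the tensor product of exactly $e(\Gamma)$ generic tuples, where $e(\Gamma)$ depends only on $\Gamma$. If $G$ is trivial then $e(\Gamma)=6$.
\item If $\bK$ is not generic, then $\prod_{i\in J}\disc(K_i)$ is a square in $\widetilde L$ for some non-empty $J\subset\{1,2,3\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a transitive group $\Gamma'\subset S_n$, let $s(\Gamma')$ be the index of its centralizer in its normalizer in $S_n$. Each $\Gamma'$-field comes from exactly $s(\Gamma')$ surjections $\mathrm{Gal}(\overline\Q/\Q)\to\Gamma'$. This gives (1) with $e(\Gamma)=s(\Gamma)/(6^3s(G))$. If $G$ is trivial, the point stabilizers are the Sylow $2$-subgroups, so $s(\Gamma)=|\Aut(S_3^3)|=6^4$.

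For (2), take the least $i$ for which $\widetilde K_i\cap\widetilde L\widetilde K_1\cdots\widetilde K_{i-1}\ne\Q$. This intersection is Galois, so it contains $\sqrt{\disc(K_i)}$. The claim follows because a quadratic character of $G\times S_3^{i-1}$ is a product of characters of the factors.
\end{proof}

For $\gamma=(\sigma_1,\sigma_2,\sigma_3,g)\in\Gamma$, set $w(\gamma):=\ind(\gamma)/(9d)$. If $p\nmid6|G|$, the inertia group at $p$ is tame, and
\begin{equation}\label{tame}
Z_p(\bK)=p^{w(\gamma_p)},\qquad \Disc_p(K_i)=p^{\ind(\sigma_i)},
\end{equation}
where $\gamma_p=(\sigma_1,\sigma_2,\sigma_3,g)$ is a generator.

\begin{lemma}\label{index}
Let $\gamma=(\sigma_1,\sigma_2,\sigma_3,g)\in\Gamma$.
\begin{enumerate}
\item If $g=1$ then $w(\gamma)\le\sum_i\ind(\sigma_i)$, with equality when at most one $\sigma_i$ is non-trivial.
\item If $g\ne1$, or if some $\sigma_i$ is a $3$-cycle, then $w(\gamma)\ge1+1/d$.
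\item If two of the $\sigma_i$ are transpositions then $w(\gamma)\ge4/3$. If all three are, then $w(\gamma)\ge13/9$.
\end{enumerate}
\end{lemma}
\begin{proof}
The index is subadditive, and $w(\sigma,1,1,1)=\ind(\sigma)$. This gives (1). Cycles of lengths $k$ and $l$ have $\gcd(k,l)\le l$ orbits on the product of their supports. Hence replacing a coordinate of $\gamma$ by $1$ cannot increase $w$. Now $w(1,1,1,g)=3\ind(g)/d\ge1+1/d$ for $g\neq1$, by \eqref{hypG}, and a single $3$-cycle gives $w=2$. An element consisting of $j$ transpositions is an involution with $3^{3-j}d$ fixed points, so it has $w=\frac32(1-3^{-j})$. This proves (2) and (3).
\end{proof}

\begin{lemma}\label{nilpotent}
There is at least one $G$-field. At most $|G|^{k+1}$ $G$-fields are unramified outside a given set of $k$ primes and $\infty$.
\end{lemma}
\begin{proof}
Existence is the theorem of Scholz, Reichardt and Shafarevich. Let $S$ be the set of primes. The Galois group of the maximal pro-$\ell$ extension unramified outside $S\cup\{\infty\}$ has abelianization a quotient of $\prod_{p\in S}\Z_p^\times$. By Burnside's basis theorem it is generated by $k+1$ elements. The bound follows since $G$ is the product of its Sylow subgroups.
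\end{proof}

\begin{lemma}\label{product}
For $i=1,2,3$, let $F_i(x)$ count the elements up to $x$ of a multiset of positive integers. Let $F(x)$ count the triples, one element from each multiset, with product at most $x$.
\begin{enumerate}
\item If $F_i(x)\sim C_ix$ with $C_i>0$, then $F(x)\sim\frac12C_1C_2C_3\,x(\log x)^2$.
\item If $F_i(x)\le C_ix$ for all $x\ge1$, then $F(x)\le C_1C_2C_3\,x(1+\log x)^2$ for all $x\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply \cite[Lemma 3.1]{Wan} twice. For (2), we have $F(x)\le C_3x\sum_{s_1,s_2\le x}(s_1s_2)^{-1}$, and partial summation gives $\sum_{s_i\le x}s_i^{-1}\le C_i(1+\log x)$.
\end{proof}

\subsection{Cubic fields and $3$-torsion}
Put $h(n):=0$ if $n$ is not squarefree. Define $H(n):=\sum_{e\mid6}h(en)$ if $\gcd(n,6)=1$, and $H(n):=0$ otherwise. Let $u(k)$ be the largest integer whose cube divides $k$.

The discriminant of a cubic \'etale algebra is $Df^2$, where $D$ is a fundamental discriminant or $1$. A prime $p>3$ divides $D$ exactly when it is partially ramified, and divides $f$ exactly when it is totally ramified.

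\begin{proposition}\label{facts}
Let $D$ be a fundamental discriminant or $1$, and let $n$ be the prime-to-$6$ part of $|D|$.
\begin{enumerate}
\item We have $H(n)\ll n^{1/3+\epsilon}$.
\item There are $\frac12(\#\Cl(\Q(\sqrt D))[3]-1)$ cubic fields of discriminant $D$.
\item There are $O(3^{\omega(f)}H(n))$ cubic \'etale algebras of discriminant $Df^2$.
\item There are $O(k^\epsilon u(k)H(n))$ cubic rings of discriminant $Dk^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) is proved in \cite{EV}. Parts (2) and (3) follow from Hasse's description of cubic fields by ring class groups \cite{Has}, together with the inequality $\#\Cl(\Q(\sqrt D))[3]\le H(n)$ given by Scholz's reflection theorem \cite{Sch}. The orders of a cubic \'etale algebra $E$, counted by index, have generating series $\zeta(2s)\zeta(3s-1)\zeta_E(s)/\zeta_E(2s)$ by \cite{DW}. So $O(k^\epsilon u(k))$ of them have index $k$, and (4) follows from (3).
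\end{proof}

\begin{theorem}\label{DHlocal}
\begin{enumerate}
\item Let $S$ be a finite set of primes, and let $A_p$ be a cubic \'etale $\Q_p$-algebra for each $p\in S$. The number of non-cyclic cubic fields $K$ with $\Disc(K)\le X$ and $K\otimes\Q_p\simeq A_p$ for $p\in S$ is asymptotic to
\[\frac X3\prod_{p\in S}\frac{1-p^{-1}}{|\Aut A_p|\Disc(A_p)}\prod_{p\notin S}(1-p^{-3}).\]
\item Uniformly in squarefree $q$, the number of cubic fields with $\Disc(K)\le X$ that are partially ramified at all $p\mid q$ is $O(X/q+qX^{5/6})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Both parts are contained in \cite[Theorem 1.3]{BTT}, since there are only $O(X^{1/2})$ cyclic cubic fields with $\Disc(K)\le X$.
\end{proof}

\begin{lemma}\label{triple}
Let $n$ be squarefree, and let $\mathfrak c$ be an ideal class of order $3$ in $\Q(\sqrt{-n})$. There are integers $P\ge1$, $a\ge1$ and $U$ such that $\frac12(U+a\sqrt{-n})$ generates the cube of an ideal in $\mathfrak c$, and
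\begin{equation}\label{mordell}
4P^3=U^2+a^2n,\qquad P\le2\sqrt n.
\end{equation}
Moreover, the following hold for every prime $p>3$ dividing $P$.
\begin{enumerate}
\item If $p\nmid n$, then $p\nmid aU$.
\item If $p\mid n$, then $p\parallel P$, $p\parallel a$ and $p^2\mid U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak a\in\mathfrak c$ be an integral ideal of least norm $P$. Minkowski's bound gives $P\le2\sqrt n$, and no rational prime divides $\mathfrak a$. Let $\xi=\frac12(U+a\sqrt{-n})$ generate $\mathfrak a^3$, with $a\ge0$. If $a=0$ then $\mathfrak a=\overline{\mathfrak a}$ and $\mathfrak c^2=1$, so in fact $a\ge1$. Taking norms gives \eqref{mordell}.

In case (1), $p$ splits and only one prime above it divides $\mathfrak a$, so $p\nmid\xi$. By \eqref{mordell}, $p$ divides both of $a$ and $U$ or neither, so it divides neither. In case (2), the prime above $p$ divides $\mathfrak a$ exactly once, so $\min(2v_p(U),2v_p(a)+1)=3$.
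\end{proof}

We fix such a triple $(P,a,U)$ for every class of order $3$. The pair $(P,U)$ determines $n$, $a$ and $\mathfrak c$.

\section{Local uniformity estimates}\label{s3}
Define
\[S(X;q):=\sum_{n\le X,\ q\mid n}H(n),\qquad H^*(q):=\sup_{X>0}\frac qX\,S(X;q).\]
Both vanish unless $q$ is squarefree and prime to $6$, in which case $H^*(q)\ge1$. We assume in the next two subsections that $q$ has these properties.

\begin{proposition}\label{pointwise}
We have $H^*(q)\ll q^{2/5+\epsilon}$.
\end{proposition}

By Proposition \ref{facts}(2) and Theorem \ref{DHlocal}(2),
\begin{equation}\label{long}
S(X;q)\ll X/q\qquad(X\ge q^{11}).
\end{equation}
It remains to treat $q\le X\le q^{11}$, where factors $X^\epsilon$ are harmless.

\subsection{Elementary bounds}
Let $R(X;q)$ be the number of cubic rings whose discriminant is non-zero, divisible by $q$, and at most $X$ in absolute value.

\begin{lemma}\label{elementary}
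Both $S(X;q)$ and $R(X;q)$ are $O\big(X^\epsilon(X^{5/4}/q+X^{1/2})\big)$.
\end{lemma}
\begin{proof}
We may assume that $q\le X$. The trivial classes contribute $O(X/q)$ to $S(X;q)$. The others give distinct pairs $(P,U)$ with $P\ll X^{1/2}$, $U\ll X^{3/4}$ and $U^2\equiv4P^3\pmod q$. For each $P$ there are $O(2^{\omega(q)}(X^{3/4}/q+1))$ values of $U$. This bounds $S(X;q)$.

If $q\mid Dk^2$, then $q/\gcd(q,k)$ divides $D$. By Proposition \ref{facts}(4),
\[R(X;q)\ll X^\epsilon\sum_{k\le\sqrt X}u(k)\,S\Big(\frac X{k^2};\frac q{\gcd(q,k)}\Big)\ll X^\epsilon\sum_{k\le\sqrt X}u(k)\Big(\frac{X^{5/4}}{qk^{3/2}}+\frac{X^{1/2}}k\Big).\]
To finish, note that $u(k)\le k^{1/3}$ and $\sum_{k\le X}u(k)/k\ll\log2X$.
\end{proof}

\subsection{Shintani zeta functions and orders}
Let
\[\xi_q(s):=\sum_R|\Aut R|^{-1}|\disc R|^{-s},\]
summed over the cubic rings $R$ with non-zero discriminant divisible by $q$. We use the following results of Shintani \cite{Shi} and Taniguchi--Thorne \cite{TT}; see also \cite[Section 2]{BTT}.

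The function $\xi_q$ continues meromorphically to $\C$, with polynomial growth in vertical strips. It is holomorphic apart from simple poles at $1$ and $5/6$. The residues are linear combinations, with absolute coefficients, of
\[\prod_{p\mid q}(p^{-1}+p^{-2}-p^{-3}),\qquad\prod_{p\mid q}(2p^{-1}-p^{-2}),\qquad\prod_{p\mid q}(p^{-1}+p^{-4/3}-p^{-7/3}).\]
In particular they are $O(q^{-1+\epsilon})$. For $\Re s>1$ there is a functional equation
\begin{equation}\label{FE}
\xi_q(1-s)=q^{4s}\sum_y\Delta_{\pm}(s)\frac{\widehat\Psi_q(y)}{|\mathrm{Stab}(y)|}\,|\disc y|^{-s}.
\end{equation}
Here $y$ runs over the $\mathrm{GL}_2(\Z)$-classes of integral binary cubic forms with middle coefficients divisible by $3$ and $\disc y\ne0$, and $\pm$ is the sign of $\disc y$. The factors $\Delta_\pm(s)$ are independent of $q$, and are holomorphic with polynomial growth in vertical strips for $\Re s>1/6$. Finally, $\widehat\Psi_q=\prod_{p\mid q}\widehat\Psi_p$, where
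\[\widehat\Psi_p(y)=\begin{cases}p^{-1}+p^{-2}-p^{-3}&\text{if }p\mid y,\\ p^{-2}-p^{-3}&\text{if }p\nmid y\text{ and }p\mid\disc y,\\ -p^{-3}&\text{if }p\nmid\disc y.\end{cases}\]

\begin{lemma}\label{rings}
If $T\ge q^{12/5}$, then $R(2T;q)-R(T;q)\ll T^{1+\epsilon}/q$.
\end{lemma}
\begin{proof}
We first bound the coefficients in \eqref{FE}. Given $y$, let $q_0$ be the largest divisor of $q$ that divides $y$, and put $q_1:=\gcd(q/q_0,\disc y)$. Then $|\widehat\Psi_q(y)|\ll q_0^2q_1q^{-3+\epsilon}$. By the Delone--Faddeev correspondence applied to $y/q_0$, at most $R(W/q_0^4;q_1)$ classes with $|\disc y|\le W$ have given $q_0$ and $q_1$. Lemma \ref{elementary} therefore gives
\begin{equation}\label{dualsum}
\sum_{|\disc y|\le W}|\widehat\Psi_q(y)|\ll(qW)^\epsilon\big(W^{5/4}q^{-3}+W^{1/2}q^{-2}\big).
\end{equation}

Fix a smooth $\psi\ge0$ with compact support in $(0,\infty)$ and $\psi\ge6$ on $[1,2]$. Its Mellin transform $\widetilde\psi$ is entire and decays rapidly in vertical strips. Since $|\Aut R|\le6$,
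\[R(2T;q)-R(T;q)\le\frac1{2\pi i}\int_{(2)}\xi_q(s)\widetilde\psi(s)T^s\,ds.\]
Move the line to $\Re s=-1$. The residues contribute $O(Tq^{-1+\epsilon})$. Put $W_0:=q^4/T$. By \eqref{FE}, the new integral is
\[T\sum_y\frac{\widehat\Psi_q(y)}{|\mathrm{Stab}(y)|}\,\Phi_\pm\Big(\frac{|\disc y|}{W_0}\Big),\qquad \Phi_\pm(x):=\frac1{2\pi i}\int_{(2)}\Delta_\pm(s)\widetilde\psi(1-s)x^{-s}\,ds.\]
The last contour may be moved to $\Re s=1/4$, so $\Phi_\pm(x)\ll\min(x^{-1/4},x^{-2})$. Applying \eqref{dualsum} in dyadic ranges bounds the new integral by
\[q^\epsilon T\big(W_0^{5/4}q^{-3}+W_0^{1/2}q^{-2}\big)=q^\epsilon\big(q^2T^{-1/4}+T^{1/2}\big).\]
This is $O(T^{1+\epsilon}/q)$ when $T\ge q^{12/5}$.
\end{proof}

\begin{lemma}\label{amplify}
We have $S(X;q)\ll X^\epsilon\big(X/q+q^{1/5}X^{1/2}\big)$.
\end{lemma}
\begin{proof}
We may assume that $X$ is large and $q\le X$, and it suffices to bound the terms with $X/2<n\le X$. These involve negative fundamental discriminants $D$ with $q\mid D$ and $X/2<|D|\le24X$. The trivial classes contribute $O(X/q)$. By Proposition \ref{facts}(2), it remains to count the cubic fields with these discriminants.

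Fix $0<\delta<1/4$. Put $z:=X^\delta\max(1,q^{6/5}X^{-1/2})\le X$, and let $\mathcal P$ be the set of primes in $(z,2z]$. Call $D$ \emph{exceptional} if $\sum_{p\in\mathcal P}\left(\frac Dp\right)>\frac12\#\mathcal P$. With $k:=\lceil2/\delta\rceil$, the large sieve for primitive Dirichlet characters gives
\[\sum_D\Big|\sum_{p\in\mathcal P}\Big(\frac Dp\Big)\Big|^{2k}\ll\big(X^2+(2z)^k\big)\,k!\,(\#\mathcal P)^k\ll_\delta z^k(\#\mathcal P)^k.\]
So there are $O_\delta((\log X)^k)$ exceptional $D$. By Proposition \ref{facts}(1) they account for $O_\delta(X^{1/2})$ fields.

Let $K$ be a cubic field whose discriminant $D$ is not exceptional. At least a quarter of the primes $p\in\mathcal P$ have $\left(\frac Dp\right)\ne1$, and each of these lies below a prime $\fp$ of $K$ of degree one. The ring $\Z+p\fp^{-1}$ has index $p$ in $\cO_K$, and so has discriminant $Dp^2$. Distinct pairs $(K,p)$ give non-isomorphic rings. Since $q^{12/5}\le Xz^2/2<|D|p^2\le96Xz^2$, Lemma \ref{rings} shows that there are $O(X^{1+\epsilon}z^2/q)$ pairs. The number of fields $K$ is therefore
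\[\ll X^{1+\epsilon}z/q\ll X^{\delta+\epsilon}\big(X/q+q^{1/5}X^{1/2}\big).\]
As $\delta$ is arbitrarily small, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pointwise}]
Proposition \ref{facts}(1), Lemma \ref{elementary} and Lemma \ref{amplify} give, respectively,
\[\frac qX\,S(X;q)\ll q^\epsilon\cdot\begin{cases}X^{1/3}&\text{if }X\le q^{6/5},\\ X^{1/4}+qX^{-1/2}&\text{if }q^{6/5}\le X\le q^{8/5},\\ 1+q^{6/5}X^{-1/2}&\text{if }q^{8/5}\le X\le q^{11}.\end{cases}\]
Each bound is $O(q^{2/5+\epsilon})$ in its range, and \eqref{long} covers larger $X$.
\end{proof}

\subsection{Uniformity estimate for cubic fields}

\begin{lemma}\label{cubiccount}
Let $qq'$ be squarefree and prime to $6$. The number of cubic fields with $\Disc(K)\le X$ that are partially ramified at all $p\mid q$ and totally ramified at all $p\mid q'$ is
\[\ll3^{\omega(q')}H^*(q)\,\frac X{qq'^2}.\]
\end{lemma}
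\begin{proof}
Such a field has discriminant $D(q'f)^2$ with $q\mid D$. By Proposition \ref{facts}(3), the count is $\ll\sum_f3^{\omega(q'f)}S(X/(q'f)^2;q)$. Now use the definition of $H^*$ and the convergence of $\sum_f3^{\omega(f)}f^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
We may assume that $q$ is prime to $6$. Apply Lemma \ref{cubiccount} and Proposition \ref{pointwise} to each of the $2^{\omega(q)}$ factorizations of $q$.
\end{proof}

\section{A second moment estimate}\label{s4}

\begin{proposition}\label{second}
We have $\sum_{n\le X}h(n)^2\ll X^{1+\epsilon}$.
\end{proposition}

Define the \emph{type} of a class of order $3$, with triple $(P,a,U)$, to be
\[\big(v_2(a),\ v_3(a),\ \lfloor\log_2a\rfloor,\ \gcd(P,n)\big).\]
Since $a\ll n^{1/4}$ by \eqref{mordell}, there are $O(n^\epsilon)$ types for each $n$. Two classes of order $3$ in the same field, with triples $(P,a,U)$ and $(P',a',U')$, form a \emph{good pair} if they have the same type and $a/a'$ is not the cube of a rational number. We first dispose of cube ratios, and then count good pairs.

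\subsection{Cube ratios}

\begin{lemma}\label{cubes}
Let $n$ be squarefree and $a_0$ cubefree. The number of classes of order $3$ in $\Q(\sqrt{-n})$ for which $a/a_0$ is a cube is $O(n^\epsilon h(n)^{0.91})$.
\end{lemma}
\begin{proof}
We may assume that $n$ is large and $a_0\ll n^{1/4}$. Put $k:=16a_0^2n$, and let $\mathcal E$ be the curve $y^2=x^3-k$. Descent by $3$-isogeny gives (see \cite{Fou}, and \cite[Section 4]{HV})
\begin{equation}\label{rank}
\rho:=\operatorname{rank}\mathcal E(\Q)\le2\log_3h(n)+O(\omega(k)).
\end{equation}
Let $\mathcal E'\subset\mathcal E(\Q)$ be the subgroup of points with non-singular reduction on this model at every prime. For $p>3$ the model is minimal, with good or additive reduction, so the local index is at most $4$. For $p=2,3$ the valuation of $k$ is bounded, so only finitely many models over $\Z_p$ occur up to isomorphism. Hence $[\mathcal E(\Q):\mathcal E']\ll4^{\omega(k)}$.

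For $Q\in\mathcal E(\Q)$ write $x(Q)=r/s$ in lowest terms, with $(r,s)=(1,0)$ at the origin. Put $\ell(Q):=\log\max(|r|,k^{1/3}|s|)$. The duplication formula is
\[x(2Q)=\frac{9x^4-8xy^2}{4y^2}=\frac{r(r^3+8ks^3)}{4s(r^3-ks^3)}.\]
If a prime divides the last numerator and denominator, then $Q$ has singular reduction there. The binary forms $r(r^3+8s_1^3)$ and $4s_1(r^3-s_1^3)$ have no common zero. Taking $s_1=k^{1/3}s$, we get $\ell(2Q)\le4\ell(Q)+O(1)$ for all $Q$, and $\ell(2Q)=4\ell(Q)+O(1)$ on $\mathcal E'$, with absolute constants. So the canonical height $\hat h(Q):=\lim_j4^{-j}\ell(2^jQ)$ satisfies
\[\hat h(Q)\le\ell(Q)+O(1)\ \text{ on }\mathcal E(\Q),\qquad\hat h(Q)\ge\tfrac13\log n-O(1)\ \text{ on }\mathcal E'\setminus\{0\}.\]

A class with $a=a_0v^3$ gives the point $Q=(4P/v^2,4U/v^3)\in\mathcal E(\Q)$. This point determines $\frac12(U+a\sqrt{-n})/v^3$, and hence the class. By \eqref{mordell} we have $k^{1/3}v^2\le4P$, so $\hat h(Q)\le\frac12\log n+O(1)$. Note that $\sqrt{2/3}>0.81$. After rescaling, those of our points that lie in one coset of $\mathcal E'$ lie in the unit ball of $\R^\rho$, at mutual distance at least $0.81$.

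Lifting the ball to a hemisphere in $\R^{\rho+1}$ does not decrease distances. The Kabatiansky--Levenshtein bound (\cite{KL}, \cite[Chapter 9]{CS}) states that, for fixed $\vartheta\le60^\circ$, a set of unit vectors in $\R^l$ with mutual angles at least $\vartheta$ has at most $(\sin\frac\vartheta2)^{-l}2^{-(0.599+o(1))l}$ elements. As $2^{-0.599}/0.405<1.64$, each coset contains $O(1.64^\rho)$ of our points. The lemma follows from \eqref{rank}, because $2\log_31.64<0.91$.
\end{proof}

\subsection{A packet of lattices}
Write $\mu(\Lambda)$ for the length of a shortest non-zero vector of a lattice $\Lambda$, and $\Lambda^*$ for the dual lattice.

\begin{lemma}\label{planes}
Let $\Lambda\subset\R^4$ have covolume $1$, and let $r\ge1$. The number of decomposable $\Xi\in\bigwedge^2\Lambda$ with $\|\Xi\|\le r$ is
\[\ll r^{4+\epsilon}\big(1+\mu(\Lambda)^{-2}+\mu(\Lambda^*)^{-2}\big).\]
\end{lemma}
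\begin{proof}
Let $\mu_1\le\dots\le\mu_4$ be the successive minima, so that $\mu_1\mu_2\mu_3\mu_4\asymp1$ and $\mu_4\asymp\mu(\Lambda^*)^{-1}$. In a reduced basis, the coordinates of $\Xi$ satisfy
\[x_{ij}\ll r/(\mu_i\mu_j),\qquad x_{12}x_{34}-x_{13}x_{24}+x_{14}x_{23}=0.\]
Each of the three products is $O(r^2)$. Put $A_1:=\mu_3\mu_4$, $A_2:=\mu_2\mu_4$ and $A_3:=\max(\mu_1\mu_4,\mu_2\mu_3)$. These are all $\gg1$. Given the value of the $i$-th product, its factors can be chosen in $O(r^\epsilon)$ ways if the value is non-zero, and in $O(rA_i)$ ways otherwise. Either none, one or all of the products vanish. So the total is $O(r^{4+\epsilon}+r^{3+\epsilon}A_1A_2A_3)$. Finally, $A_1A_2A_3\asymp\max(\mu_4^2,\mu_1^{-2})$.
\end{proof}

For the rest of this subsection, fix coprime positive integers $\alpha,\beta$ such that $m:=\alpha\beta$ is prime to $6$ and $\alpha/\beta$ is not a cube. Put
\[\theta:=(\alpha/\beta)^{1/3},\qquad E:=\Q(\theta),\qquad\eta_1:=\beta\theta,\qquad\eta_2:=\alpha/\theta.\]
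The ring $\Z+\Z\eta_1+\Z\eta_2$ has discriminant $-27m^2$. Let $\cO$ be the order that agrees with it away from $3$ and is maximal at $3$. Then $|\disc\cO|=3^jm^2$ with $j\in\{1,3\}$, and $\cO$ is maximal at every $p\nmid m$.

For $p\mid m$ we have $\cO_p=\Z_p[\pi]$ with $\pi^3\in m\Z_p^\times$, where $\pi=\eta_1$ if $p\mid\alpha$ and $\pi=\eta_2$ if $p\mid\beta$. Let $\fm$ be the invertible ideal with $\fm_p=\pi\cO_p$ for $p\mid m$ and $\fm_p=\cO_p$ otherwise. Then $\cO/\fm=\Z/m\Z$. The index $i_p:=[\cO_{E,p}:\cO_p]$ satisfies
\begin{equation}\label{ip}
i_p\le p^{v_p(m)},\qquad i_p=1\ \text{ if }v_p(m)\le1,\qquad[\cO_{E,p}^\times:\cO_p^\times]\le2i_p.
\end{equation}
The first statement follows from the discriminant and the second from Eisenstein's criterion. The third holds because, for $p\mid m$, the ring $\cO_p$ is local with residue field $\mathbb F_p$.

\begin{definition}
Let $\lambda\in(\Z/m\Z)^\times$. A \emph{$\lambda$-pair} $(I,\phi)$ consists of an invertible fractional $\cO$-ideal $I$ and an $\cO$-linear surjection $\phi:I\to\cO/\fm$ such that
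\begin{equation}\label{cube}
\phi(\zeta)^3\equiv\lambda\Nm(\zeta)/\Nm(I)\pmod m\qquad(\zeta\in I).
\end{equation}
Its lattice is $\Lambda(I,\phi):=\{(z,\zeta)\in\Z\oplus I:z\equiv\phi(\zeta)\bmod m\}$.
\end{definition}

Since $\Nm(c_0+c_1\pi+c_2\pi^2)\equiv c_0^3\pmod{m\Z_p}$, it suffices to check \eqref{cube} on a generator of $I_p$ for each $p\mid m$. For given $I$ there are at most $3^{\omega(m)}$ choices of $\phi$.

Write $\zeta^{(1)}$ for the real embedding of $\zeta\in E\otimes\R$, and $\zeta^{(2)},\zeta^{(3)}$ for the complex ones. Give $\R\oplus(E\otimes\R)$ the Euclidean norm with $\|(z,\zeta)\|^2=z^2+\sum_i|\zeta^{(i)}|^2$. Set
\[T_I:=\{t\in(E\otimes\R)^\times:\Nm(t)\Nm(I)=3^{-j/2}m^{-3/2}\},\qquad g_t(z,\zeta):=(m^{-1/2}z,\,t\zeta).\]
For $t\in T_I$ the lattice $g_t\Lambda(I,\phi)$ has covolume $1$. We identify $T_I$ with $\C^\times$ by $t\mapsto t^{(2)}$, and give it a fixed Haar measure of $\C^\times$. The group $E^+$ of elements of positive norm acts on the triples $(I,\phi,t)$ by
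\[x\cdot(I,\phi,t)=\big(xI,\ \phi(x^{-1}\,\cdot\,),\ x^{-1}t\big).\]
This action preserves the measure and the lattice $g_t\Lambda(I,\phi)$. Let $\cX_\lambda$ be the quotient, and let $\Lambda$ denote the lattice attached to a point of $\cX_\lambda$.

\begin{lemma}\label{dual}
Put $\lambda':=-3^{3-j}\lambda^{-1}$. There is a measure-preserving bijection $\cX_\lambda\to\cX_{\lambda'}$ that takes each lattice to one isometric to its dual.
\end{lemma}
\begin{proof}
We take duals for the form $zz'+\Tr(\zeta\zeta')$, which differs from the Euclidean form by an isometry. Let $\Lambda_0=\Lambda(I,\phi)$. The dual of $g_t\Lambda_0$ is $g_{t'}(m\Lambda_0^*)$, where $t'=(mt)^{-1}$. Let $I'$ be $m$ times the trace dual of $\fm I$. For $p\nmid m$ we have $m\Lambda_{0,p}^*=\Z_p\oplus I'_p$.

For $p\mid m$, write $I_p=\iota\cO_p$ and lift $\phi(\iota)$ to $c\in\Z_p^\times$. Then $\Lambda_{0,p}=\Z_p(c,\iota)+(0\oplus\pi I_p)$. The trace dual of $\cO_p$ is $\pi^{-2}\cO_p$, so $I'_p=\iota^{-1}\cO_p$ and
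\[m\Lambda_{0,p}^*=\{(z,\zeta)\in\Z_p\oplus I'_p:cz+\Tr(\iota\zeta)\in m\Z_p\}.\]
Thus $m\Lambda_0^*=\Lambda(I',\phi')$, where $\phi'$ is $\cO$-linear and $\phi'(\iota^{-1})=-3/c$. Since $\Nm(I')=3^{-j}/\Nm(I)$, condition \eqref{cube} for $(I,\phi)$ says exactly that $(I',\phi')$ is a $\lambda'$-pair. The map $(I,\phi,t)\mapsto(I',\phi',t')$ respects $E^+$-orbits and the measure, and applying it twice gives the identity.
\end{proof}

\begin{lemma}\label{cusp}
Uniformly in $\lambda$,
\[\int_{\cX_\lambda}\big(1+\mu(\Lambda)^{-2}+\mu(\Lambda^*)^{-2}\big)\ll\frac{m^{2+\epsilon}}{\rad(m)}.\]
\end{lemma}
\begin{proof}
The product of the class number and regulator of $\cO$ equals that of $\cO_E$ multiplied by $\prod_p[\cO_{E,p}^\times:\cO_p^\times]$. For $\cO_E$ the product is $O(\Disc(E)^{1/2+\epsilon})$. So \eqref{ip} gives $\operatorname{vol}(\cX_\lambda)\ll m^{1+\epsilon}$. By Lemma \ref{dual}, it remains to treat $\mu(\Lambda)^{-2}$. For $0<\delta<1$, let
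\[V(\delta):=\int_{\cX_\lambda}\#\{v\in\Lambda:0<\|v\|\le\delta\}.\]

A vector $v=g_t(z,\zeta)$ counted here has $\zeta\ne0$, since $\zeta=0$ forces $m\mid z$ and $\|v\|\ge1$. At the cost of a factor $2$ we may assume that $\zeta\in E^+$. We unfold the integral by using the action of $E^+$ to move $\zeta$ to $1$. Then $I^{-1}$ is an invertible integral ideal, of norm $k$ say, and
\begin{equation}\label{zk}
|z|\le\delta m^{1/2},\qquad k\ll\delta^3m^{3/2},\qquad z^3\equiv\lambda k\pmod m.
\end{equation}
Here the bound for $k$ comes from $\Nm(t)\le\delta^3$. In particular, $V(\delta)=0$ unless $\delta\gg m^{-1/2}$. The set of $t\in T_I$ with $\|t\|\le1$ has measure $O(\log2m)$, because on it $m^{-3/4}\ll|t^{(2)}|\le1$.

Extending ideals to $\cO_E$ and using \eqref{ip}, we see that there are $O(m^\epsilon\prod_{p\mid k}i_p)$ invertible ideals of norm $k$. By \eqref{zk}, a prime dividing $m$ divides $k$ if and only if it divides $z$. Hence
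\[V(\delta)\ll m^\epsilon\sum_{(z,k)}\ \prod_{p\mid\gcd(z,m)}i_p,\]
summed over the solutions of \eqref{zk} with $k\ge1$.

Put $m':=m/\rad(m)$. For each $z\ne0$ there are $O(1+\delta^3m^{1/2})$ values of $k$, and
\[\sum_{0<|z|\le\delta\sqrt m}\ \prod_{p\mid\gcd(z,m)}i_p\le\sum_{e\mid\rad(m)}\frac{2\delta m^{1/2}}e\prod_{p\mid e}p^{v_p(m)}\ll\delta m^{1/2+\epsilon}m'.\]
For $z=0$ there are $O(\delta^3m^{1/2})$ values of $k$, and $\prod_pi_p\le m^{1/2}m'$ by \eqref{ip}. For $m^{-1/2}\ll\delta<1$ we conclude that
\[V(\delta)\ll m^\epsilon m'\big(\delta m^{1/2}+\delta^3m\big)\ll\delta^2m^{1+\epsilon}m'.\]
The set where $\mu(\Lambda)\le\delta$ has measure at most $V(\delta)$. Summing over $O(\log2m)$ dyadic values of $\delta$ proves the lemma.
\end{proof}

\subsection{Counting good pairs}

\begin{proposition}\label{goodpairs}
Let $\alpha,\beta$ be coprime positive integers. The number of good pairs with $n\le X$ and $a/a'=\alpha/\beta$ is $O(X^{1+\epsilon}/\rad(\alpha\beta))$.
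\end{proposition}
\begin{proof}
Consider such a pair. Since the types agree, $m=\alpha\beta$ is prime to $6$ and $\alpha\asymp\beta$. Also $m\ll X^{1/2}$. We use the notation of the previous subsection.

We claim that $\gcd(P,\alpha)=1$. A common prime factor $p$ would divide $n$, by Lemma \ref{triple}(1). It would then divide $P'$, since the types agree. Lemma \ref{triple}(2) would give $p\parallel a$ and $p\parallel a'$, which contradicts $p\mid\alpha$. In the same way, $\gcd(P',\beta)=1$.

Set $e_\pm:=\beta U\pm\alpha U'$ and $\nu:=P\theta^{-1}-P'\theta\in E^\times$. Eliminating $n$ from the two equations \eqref{mordell} gives
\begin{equation}\label{factor}
e_+e_-=4(\beta^2P^3-\alpha^2P'^3)=4m\Nm(\nu)\ne0.
\end{equation}
Since $\alpha\mid a$ and $\beta\mid a'$, the same equations give
\begin{equation}\label{cong}
e_-^2\equiv4\beta^2P^3\pmod\alpha,\qquad e_-^2\equiv4\alpha^2P'^3\pmod\beta.
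\end{equation}
In particular, $e_-$ is prime to $m$.

\smallskip
\emph{Step 1: an ideal.} We construct an ideal $\fB\subset\cO$ prime to $m$, with $\nu\in\fB_p$ for all $p\nmid m$, whose norm is $B=|e_-|/\kappa$ for some $\kappa\mid36$.

Let $p\nmid m$. Then $\cO_p$ is maximal and contains $\nu$. Call $k$ \emph{attainable} if $\nu\cO_p$ has an ideal divisor of norm $p^k$. The attainable exponents run from $0$ to $v_p(\Nm\nu)$ in steps of at most $3$. By \eqref{factor}, for $p=2,3$ one of them lies between $v_p(e_-)-2$ and $v_p(e_-)$. For $p>3$ we check that $v_p(e_-)$ itself is attainable.
\begin{itemize}
\item Suppose that $p\nmid\gcd(P,P')$. Modulo any prime above $p$ that divides $\nu$, both $\theta^2$ and $\theta^3$ lie in $\mathbb F_p^\times$. As $\cO_p=\Z_p[\theta]$, that prime has degree one. So every exponent up to $v_p(\Nm\nu)$ is attainable.
\item Suppose that $p\mid\gcd(P,P')$ and $p\nmid n$. Then $p$ does not divide $e_++e_-=2\beta U$. So $v_p(e_-)$ is $0$ or $v_p(\Nm\nu)$.
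\item Suppose that $p\mid\gcd(P,P')$ and $p\mid n$. Then $p\parallel P$, $p\parallel P'$ and $p^2\mid e_\pm$. Put $\nu_0:=\nu/p$, so that $v_p(\Nm\nu_0)\ge v_p(e_-)-1\ge1$. As in the first case, the primes above $p$ dividing $\nu_0$ have degree one. If $\fp$ is one of them, then $\fp\nu_0$ divides $\nu$. So every exponent up to $v_p(\Nm\nu_0)+1$ is attainable.
\end{itemize}

\smallskip
\emph{Step 2: a lattice and a plane.} Let $I:=\fm\fB$, of norm $mB$. It is generated by $\eta_1$ at $p\mid\alpha$ and by $\eta_2$ at $p\mid\beta$. Define $\phi$ by
\begin{equation}\label{phi}
\phi(\eta_1)=\beta P/B\ \text{ at }p\mid\alpha,\qquad\phi(\eta_2)=\alpha P'/B\ \text{ at }p\mid\beta.
\end{equation}
We have $\Nm(\eta_1)/\Nm(I)=\beta/B$ and $\Nm(\eta_2)/\Nm(I)=\alpha/B$. So \eqref{cong} shows that $(I,\phi)$ is a $\lambda$-pair for $\lambda=\kappa^2/4$. Both formulas in \eqref{phi} in fact hold at every $p\mid m$. For instance, at $p\mid\alpha$ we have $\eta_2=\eta_1^2/\beta\in\fm_pI_p$, so both sides of the second formula vanish. Write $\mathbf e=(1,0)\in\Q\oplus E$, and put
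\[\Xi:=B\,\Big(\frac{\beta P}B,\eta_1\Big)\wedge\Big(\frac{\alpha P'}B,\eta_2\Big)=\mathbf e\wedge m\nu+B\,\eta_1\wedge\eta_2.\]
This is a decomposable element of $\bigwedge^2\Lambda(I,\phi)$. At $p\mid m$ this is clear from the first expression. At $p\nmid m$ it follows from the second, because $\nu\in I_p$ and $[\cO_p:I_p]\bigwedge^2\cO_p\subset\bigwedge^2I_p$.

\smallskip
\emph{Step 3: the size of the plane.} Define $r_0$ by $\max(P,P')=mr_0^2$. By \eqref{mordell} we have $|e_\pm|\ll m^2r_0^3$, and so $B\ll m^2r_0^3$. Since $P,P'>0$ and $\alpha\asymp\beta$, we have $|\nu^{(2)}|\asymp mr_0^2$. Then \eqref{factor} gives
\[|\nu^{(1)}|=\frac{|e_+e_-|}{4m|\nu^{(2)}|^2}\ll\frac B{mr_0}.\]
Consider the $t\in T_I$ with $1\le m^{3/2}r_0|t^{(2)}|\le2$. They form a set whose measure is a positive absolute constant, and on it $t^{(1)}\asymp m^{1/2}r_0^2/B$. Each coordinate of $\eta_1\wedge\eta_2$ has absolute value $\sqrt3\,m$. So, up to constant factors, the coordinates of $g_t\Xi$ have absolute values
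\[m^{1/2}|t^{(1)}\nu^{(1)}|,\qquad m^{1/2}|t^{(2)}\nu^{(2)}|,\qquad mB|t^{(1)}t^{(2)}|,\qquad mB|t^{(2)}|^2.\]
Each of these is $O(r_0)$. Hence $\|g_t\Xi\|\le r:=CX^{1/4}m^{-1/2}$, for an absolute constant $C$ that we take large enough to ensure $r\ge1$.

\smallskip
\emph{Step 4: the count.} Suppose that $x\in E^+$ carries a triple $(I,\phi,\Xi)$ constructed above to another such triple $(\tilde I,\tilde\phi,\tilde\Xi)$. Then multiplication by $x$ preserves the plane $\Q\eta_1+\Q\eta_2$. As $E$ is a cubic field, this forces $x\in\Q$. Comparing the coefficients of $\eta_1\wedge\eta_2$ gives $\tilde B=x^2B$, and comparing norms of ideals gives $\tilde B=x^3B$. So $x=1$ and $\tilde\nu=\nu$.

Thus our triples have trivial stabilizers, and different values of $(P,P')$ give different $E^+$-orbits. By unfolding and Step 3, the number of values of $(P,P')$ is
\[\ll\sum_{\kappa\mid36}\int_{\cX_{\kappa^2/4}}\#\Big\{\Xi\in\textstyle\bigwedge^2\Lambda\text{ decomposable}:\|\Xi\|\le r\Big\}.\]
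By Lemmas \ref{planes} and \ref{cusp}, this is
\[\ll\frac{r^{4+\epsilon}m^{2+\epsilon}}{\rad(m)}\ll\frac{X^{1+\epsilon}}{\rad(m)}.\]
Given $(P,P')$, equation \eqref{factor} leaves $O(X^\epsilon)$ choices for $(e_+,e_-)$. These determine $U$ and $U'$, and hence the good pair.
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}]
Let $\mathcal G(n)$ be the number of good pairs in $\Q(\sqrt{-n})$. By Cauchy--Schwarz, the number of ordered pairs of classes of order $3$ having equal type is $\gg n^{-\epsilon}(h(n)-1)^2$. By Lemma \ref{cubes}, all but $O(n^\epsilon h(n)^{1.91})$ of them are good. It follows that $h(n)^2\ll n^\epsilon(\mathcal G(n)+1)$. By Proposition \ref{goodpairs},
\[\sum_{n\le X}\mathcal G(n)\ll X^{1+\epsilon}\sum_{m\ll\sqrt X}\frac{2^{\omega(m)}}{\rad(m)}\ll X^{1+\epsilon}.\]
The last step uses the convergence of $\sum_mm^{-\epsilon}/\rad(m)$, which is clear from its Euler product.
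\end{proof}

\begin{corollary}\label{averages}
For $Q\ge1$ and every positive integer $q$,
\[\sum_{k\le Q}H^*(k)^2\ll Q^{1+\epsilon},\qquad\sum_{k\le Q}H^*(kq)\ll(Qq)^\epsilon\,Q\,H^*(q).\]
\end{corollary}
\begin{proof}
We may assume that $q$ is squarefree and prime to $6$. By \eqref{long}, for $k\le Q$ we have
\[H^*(kq)\ll1+\sum_A\frac1A\sum_{l\le A}H(lkq),\]
where $A$ runs over the powers of $2$ up to $2(Qq)^{11}$. Sum over $k$ and group the terms by the value of $lk$. The divisor bound gives $\sum_{k,l}H(lkq)\ll(Qq)^\epsilon S(AQq;q)$, and the second estimate follows. For the first, take $q=1$ and apply Cauchy--Schwarz before summing. This gives
\[\sum_{k\le Q}H^*(k)^2\ll Q+Q^\epsilon\sum_A\frac1A\sum_{n\le AQ}H(n)^2,\]
which is $O(Q^{1+\epsilon})$ by Proposition \ref{second}.
\end{proof}

\section{Proof of the main theorem}\label{s5}
Let $M(x)$ be the number of generic tuples with $Z(\bK)\le x$. By Lemma \ref{generic},
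\begin{equation}\label{NM}
N(\Gamma;X)=M\big(X^{\frac1{9d}}\big)/e(\Gamma).
\end{equation}

\begin{definition}
Let $Y\ge6|G|$. For a tuple in which $L$ is unramified at all $p>Y$, put
\[Z^Y(\bK):=\prod_{p\le Y}Z_p(\bK)\prod_{p>Y}\Disc_p(K_1)\Disc_p(K_2)\Disc_p(K_3).\]
Let $M_Y(x)$ be the number of such tuples that are generic and satisfy $Z^Y(\bK)\le x$.
\end{definition}

For a $G$-field $L$, set
\[m_p(L):=\sum_{A_1,A_2,A_3}\frac{\Disc(A_1\otimes A_2\otimes A_3\otimes_\Q L)^{-\frac1{9d}}}{|\Aut A_1|\,|\Aut A_2|\,|\Aut A_3|},\]
where the $A_i$ run over the cubic \'etale $\Q_p$-algebras.

\begin{proposition}\label{truncated}
We have $M_Y(x)=(c_Y+o(1))\,x(\log x)^2$ as $x\to\infty$, where
\[c_Y:=\frac1{54}\prod_{p>Y}(1-p^{-3})^3\sum_L\prod_{p\le Y}\Big(1-\frac1p\Big)^3m_p(L),\]
and $L$ runs over the $G$-fields unramified at all $p>Y$.
\end{proposition}
\begin{proof}
By Lemma \ref{nilpotent}, the sum over $L$ is finite. Fix $L$, and fix the algebras $K_i\otimes\Q_p$ for all $i$ and all $p\le Y$. Then $Z^Y(\bK)$ is a fixed multiple of $\prod_i\Disc(K_i)$. Theorem \ref{DHlocal}(1) and Lemma \ref{product}(1) give an asymptotic for the number of these tuples with $Z^Y(\bK)\le x$. Summing over the finitely many choices gives the stated formula, but with the non-generic tuples included.

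It remains to show that those number $o(x(\log x)^2)$. Fix $L$, a set $J$ as in Lemma \ref{generic}(2), and $i\in J$. No prime $p>Y$ can be partially ramified in $K_i$ and unramified in the other two cubic fields, since $p$ is unramified in $\widetilde L$. Repeat the count above with this behaviour forbidden at all $Y<p\le Y'$. The leading constant is multiplied by
\[\prod_{Y<p\le Y'}\Big(1-\frac{p^5}{(p^2+p+1)^3}\Big),\]
which tends to $0$ as $Y'\to\infty$.
\end{proof}

Call a prime $p\nmid6|G|$ \emph{special} for $\bK$ if it ramifies in $L$ or in at least two of the $K_i$.

\begin{proposition}\label{tail}
There is a function $\delta(Y)$, tending to $0$ as $Y\to\infty$, with the following property. For all $x\ge2$, at most $\delta(Y)\,x(\log x)^2$ tuples with $Z(\bK)\le x$ have a special prime larger than $Y$.
\end{proposition}
\begin{proof}
To each tuple attach a \emph{pattern} $\Pi$, consisting of its special primes together with an inertia generator $\gamma_p\in\Gamma$ for each of them. Let $|\Pi|$ be the number of these primes, and put $W_\Pi:=\prod_pp^{w(\gamma_p)}$. Let $q_i$ be the product of the special primes at which the $i$-th coordinate of $\gamma_p$ is a transposition, and $q_i'$ the product of those at which it is a $3$-cycle.

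Let $D_i$ be the part of $\Disc(K_i)$ that is prime to $6|G|$ and to the special primes. By \eqref{tame} and Lemma \ref{index}(1),
\[Z(\bK)\ge W_\Pi D_1D_2D_3,\qquad\Disc(K_i)\ll q_iq_i'^2D_i.\]
Fix $\Pi$. By Lemma \ref{cubiccount}, there are $O(3^{|\Pi|}H^*(q_i)\,y)$ possible fields $K_i$ with $D_i\le y$. By Lemma \ref{nilpotent}, there are $O(|G|^{|\Pi|})$ possible fields $L$. So Lemma \ref{product}(2) bounds the number of tuples with pattern $\Pi$ and $Z(\bK)\le x$ by $O(\tau_\Pi\,x(\log x)^2)$, where
\[\tau_\Pi:=(27|G|)^{|\Pi|}\,\frac{H^*(q_1)H^*(q_2)H^*(q_3)}{W_\Pi}.\]
It therefore suffices to prove that $\sum_\Pi\tau_\Pi$ converges.

For $J\subset\{1,2,3\}$, let $n_J$ be the product of the special primes at which the transpositions among $\sigma_1,\sigma_2,\sigma_3$ occur exactly in the positions $J$. Thus $q_i=\prod_{J\ni i}n_J$. If $|J|\le1$ and $p\mid n_J$, then $\gamma_p$ has $g\ne1$ or contains a $3$-cycle. So Lemma \ref{index} gives
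\begin{equation}\label{W}
W_\Pi\ge(n_\emptyset n_1n_2n_3)^{1+1/d}\,(n_{12}n_{13}n_{23})^{4/3}\,n_{123}^{13/9}.
\end{equation}
Restrict each $n_J$ to a dyadic range $[N_J,2N_J)$, and put $\mathcal N:=\prod_JN_J$. The factor $(27|G|)^{|\Pi|}$ is $O(\mathcal N^\epsilon)$, and so is the number of patterns with given $(n_J)$. We sum $H^*(q_1)H^*(q_2)H^*(q_3)$ over $n_\emptyset,n_1,n_2,n_3$ using the second estimate of Corollary \ref{averages}. The result is
\[\ll\mathcal N^\epsilon N_\emptyset N_1N_2N_3\,H^*(n_{12}n_{13}n_{123})\,H^*(n_{12}n_{23}n_{123})\,H^*(n_{13}n_{23}n_{123}).\]

Put $N':=N_{12}N_{13}N_{23}$. By symmetry, we may assume that $N_{23}$ is the largest of these three factors, so that $N_{12}N_{13}\le N'^{2/3}$. Proposition \ref{pointwise} then gives
\[H^*(n_{12}n_{13}n_{123})\ll\mathcal N^\epsilon N'^{4/15}N_{123}^{2/5}.\]
The product of the other two values of $H^*$ is at most the sum of their squares. By the first estimate of Corollary \ref{averages} and the divisor bound, its sum over $n_{12},n_{13},n_{23},n_{123}$ is $O(\mathcal N^\epsilon N'N_{123})$. In view of \eqref{W}, our dyadic block contributes
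\[\ll\mathcal N^\epsilon\,(N_\emptyset N_1N_2N_3)^{-1/d}\,N'^{-1/15}\,N_{123}^{-2/45}\]
to $\sum_\Pi\tau_\Pi$. For small $\epsilon$, the sum over all dyadic blocks converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{tame} and Lemma \ref{index}(1), we have $Z(\bK)\le Z^Y(\bK)$ whenever the latter is defined. If $\bK$ has no special prime larger than $Y$, then $Z^Y(\bK)$ is defined and equals $Z(\bK)$. Proposition \ref{tail} therefore gives
\[M_Y(x)\le M(x)\le M_Y(x)+\delta(Y)\,x(\log x)^2.\]
By Proposition \ref{truncated},
\[c_Y\le\liminf_{x\to\infty}\frac{M(x)}{x(\log x)^2}\le\limsup_{x\to\infty}\frac{M(x)}{x(\log x)^2}\le c_Y+\delta(Y).\]
Letting $Y\to\infty$, we see that $M(x)/(x(\log x)^2)$ has a finite limit $c_\infty$, and that $c_\infty=\lim_Yc_Y$. A $G$-field exists by Lemma \ref{nilpotent}, so $c_\infty\ge c_Y>0$ for large $Y$. By \eqref{NM}, the asymptotic formula holds with
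\[c(\Gamma)=\frac{c_\infty}{81d^2\,e(\Gamma)}.\]

If $G$ is trivial, then $L=\Q$, $d=1$ and $e(\Gamma)=6$. Since $54\cdot81\cdot6=26244$, we obtain the stated Euler product. For $p>3$, the mass $m_p$ equals $|\Gamma|^{-1}\sum p^{-w(\gamma)}$, summed over the pairs $(\varphi,\gamma)\in\Gamma^2$ with $\varphi\gamma\varphi^{-1}=\gamma^p$. As $\gamma^p$ is always conjugate to $\gamma$, this is the sum of $p^{-w(\gamma)}$ over the $27$ conjugacy classes. The values of $w$ are as follows, according to the number $j$ of transpositions among the coordinates.
\[\begin{array}{l|cccc}
 &j=0&j=1&j=2&j=3\\\hline
\text{no $3$-cycle}&0&1&4/3&13/9\\
\text{number of classes}&1&3&3&1\\\hline
\text{at least one $3$-cycle}&2&7/3&22/9&\\
\text{number of classes}&7&9&3&
\end{array}\]
This gives the formula for $m_p$.
\end{proof}

\end{document}
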